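\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title{Stationary distributions and phase separation for the TASEP with site disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{ABGM} Amir, Busani, Gon\c calves and Martin described the equilibria of a zero-range process through one totally ordered multi-type system, and studied how its particles overtake each other. We take this point of view for the totally asymmetric simple exclusion process (TASEP) with quenched random jump rates, and determine all of its stationary distributions. Apart from frozen steps, there is one extremal stationary distribution for each density at which the flux is not locally affine, and there are no others. For non-constant i.i.d.\ rates the flux has a plateau. We prove that no stationary distribution has a density inside the plateau, and that a system with such a density separates locally into the two phases at its endpoints, as predicted by Tripathy and Barma.
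\end{abstract}
\maketitle

\section{introduction}

In the TASEP with site disorder, a particle at $x\in\Z$ jumps to $x+1$ at rate $\alpha_x$, provided that $x+1$ is empty. The rates are chosen at random and then kept fixed. When they are all equal, Liggett \cite{L} showed that the extremal stationary distributions are the Bernoulli product measures and the frozen steps. With disorder the product form is lost, and it is natural to ask which densities still have an equilibrium.

Tripathy and Barma \cite{TB} predicted, from simulations and mean-field arguments, that disorder changes the answer. The current should be constant on an interval of densities, the plateau. At such a density the system should not be homogeneous, but should split into a low-density and a high-density phase. See Krug \cite{K} for a review.

Part of this picture has been proved. Sepp\"al\"ainen \cite{S} established the hydrodynamic limit and showed that the flux $f$ is concave. Bahadoran and Bodineau \cite{BB} proved that there is a plateau for dilute disorder under an additional assumption, and Sly \cite{Sly} proved it for all non-constant i.i.d.\ rates. Chayes and Liggett \cite{CL} studied when stationary distributions with non-zero current exist. Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS} constructed equilibria for a closed set of densities, outside which $f$ is locally affine. These results do not show that any density is missing. An affine flux does not imply this by itself, as the example of independent walkers shows. To our knowledge both the phase separation and the description of the stationary distributions have remained open. For a single slow bond, stationary distributions were studied by Basu, Sarkar and Sly \cite{BSS} using last-passage percolation.

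In this paper we classify the stationary distributions and prove local phase separation. The starting point is an idea from the work on speed processes by Amir, Angel and Valk\'o \cite{AAV} and by Amir, Busani, Gon\c calves and Martin \cite{ABGM}. There, all translation-invariant equilibria are monotone images of a single multi-type system, and particles of equal speed are shown to overtake. We first prove that in any environment all extremal stationary distributions, except the frozen steps, fit into one ordered multi-type system. A distribution inside the plateau would then split the second-class particles between the two phases into two classes of equal speed. These classes would keep overtaking. Since a pair of particles can overtake only once, a count of inversions shows that this is impossible.

Several tools come from elsewhere. The count of sign changes in Lemma \ref{lem:blocks} is Liggett's \cite{L}. The perturbation with weight $1/\tau$ is of Mermin--Wagner type; it is the idea behind the theorem of Mountford \cite{M} and Ram\'irez and Varadhan \cite{RV}, which we recover as Lemma \ref{lem:limit}. Backward paths are a form of the variational formula of \cite{S}; see also \cite{F}. The count of inversions is a discrete relative of the area estimates for distance functions in \cite{BI}. For last-passage percolation with i.i.d.\ weights, a related classification of geodesics appears in \cite{CGM}.

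Section \ref{sec:main} states the results, and Section \ref{sec:coupling} collects facts about the basic coupling. In Section \ref{sec:shock} we exclude stationary shocks and prove Theorem \ref{thm:order}. Section \ref{sec:eq} constructs equilibria in a random environment. In Section \ref{sec:over} we count overtakings and prove Theorem \ref{thm:class}. Section \ref{sec:sep} proves Theorem \ref{thm:sep}.

\section{main results}\label{sec:main}

Fix $r>0$. An environment is a sequence $\alpha\in[r,1]^{\Z}$. The process on $\{0,1\}^\Z$ has generator
\[
Lg(\eta)=\sum_x j_x(\eta)\big(g(\eta^{x,x+1})-g(\eta)\big),\qquad j_x(\eta)=\alpha_x\eta(x)(1-\eta(x+1)),
\]
where $\eta^{x,x+1}$ is $\eta$ with sites $x$ and $x+1$ exchanged. We call $\{x,x+1\}$ \emph{bond} $x$ and give it a Poisson clock of rate $\alpha_x$. Copies of the process are always run with the same clocks. A \emph{stationary coupling} is a stationary distribution for finitely many copies.

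The \emph{current} $J(\pi)=\pi(j_x)$ of a stationary distribution $\pi$ does not depend on $x$. The extremal stationary distributions with zero current are the point masses on the empty configuration, the full configuration and the \emph{steps} $\mathbf 1_{\{x>n\}}$, $n\in\Z$. Let $\cC(\alpha)$ be the set of extremal stationary distributions other than the steps, and let $J^*$ be the largest stationary current. Our first result holds in every environment.

\begin{thm}\label{thm:order}
Let $\alpha\in[r,1]^\Z$.
\begin{enumerate}
\item The set $\cC(\alpha)$ is totally ordered by stochastic domination. Any finitely many of its elements have a unique stationary coupling, and it is ordered sitewise.
\item For each $J<J^*$, at most two elements of $\cC(\alpha)$ have current $J$.
\end{enumerate}
\end{thm}

Now let $\alpha$ have a law $Q$ which is invariant and ergodic under the shifts $\theta_x$. We say that $\eta$ has \emph{density} $\rho$ if its averages over $[1,n]$ and over $[-n,-1]$ both converge to $\rho$. The height function $h$ is defined by $h(0,0)=0$, by $h(x-1,t)-h(x,t)=\eta_t(x)$, and by the rule that $h(x,\cdot)$ increases by one when a particle crosses bond $x$.

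We use two cases of the hydrodynamic limit \cite{S}. There is a continuous concave function $f$ on $[0,1]$, zero exactly at $0$ and $1$, such that for $Q$-a.e.\ $\alpha$ and every $v$, in probability,
\begin{equation}\label{hydro}
\frac{h(\lfloor vt\rfloor,t)}{t}\longrightarrow
\begin{cases}
f(\rho)-v\rho&\text{if $\eta_0$ has density $\rho$,}\\
\max_{\sigma\in[0,1]}\,(f(\sigma)-v\sigma)&\text{if $\eta_0=\mathbf 1_{\{x\le0\}}$.}
\end{cases}
\end{equation}
The exceptional set of environments can be taken independent of $\eta_0$, by comparison with flat profiles of rational slope. Since $h$ is monotone in $t$ and Lipschitz in $x$, the error in $h(\lfloor vt\rfloor,t)$ is $o(T)$ uniformly in $t\le T$.

Let $\cE$ be the closed set obtained by removing from $[0,1]$ all open intervals on which $f$ is affine. The components of $[0,1]\setminus\cE$ are called \emph{gaps}.

\begin{thm}\label{thm:class}
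For $Q$-a.e.\ $\alpha$ we have $\cC(\alpha)=\{\nu^\alpha_\rho:\rho\in\cE\}$, where $\nu_\rho^\alpha$ is concentrated on configurations of density $\rho$, has current $f(\rho)$, and increases with $\rho$. Every stationary distribution is thus a mixture of the $\nu^\alpha_\rho$ and the steps.
\end{thm}

Write $[\rho_-,\rho_+]$ for the set on which $f$ is maximal. Sly's theorem \cite{Sly} states that $\rho_-<\rho_+$ if the rates are i.i.d.\ and not constant.

\begin{cor}
For non-constant i.i.d.\ rates, and for a.e.\ $\alpha$, no stationary distribution gives positive probability to configurations with density in the non-empty interval $(\rho_-,\rho_+)$.
\end{cor}

Our last result describes what happens at the missing densities. For $\rho\in\cE$ put $\mu_\rho=Q(d\alpha)\nu_\rho^\alpha(d\eta)$. For $\rho$ in a gap $(\rho_1,\rho_2)$ put
\[
\mu_\rho=\frac{\rho_2-\rho}{\rho_2-\rho_1}\,\mu_{\rho_1}+\frac{\rho-\rho_1}{\rho_2-\rho_1}\,\mu_{\rho_2}.
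\]

\begin{thm}\label{thm:sep}
Let $\rho\in(0,1)$.
\begin{enumerate}
\item If $(\alpha,\eta_0)$ is translation invariant and $\eta_0$ has density $\rho$ a.s., then the law of $(\alpha,\eta_t)$ converges weakly to $\mu_\rho$ as $t\to\infty$.
\item Take i.i.d.\ rates on the ring $\Z/N\Z$, and let $\eta$ be stationary with $\lfloor\rho N\rfloor$ particles. Then the law of $(\alpha,\eta)$ converges locally to $\mu_\rho$ as $N\to\infty$.
\end{enumerate}
\end{thm}

In the plateau, then, a large fixed window at a late time is in the pure phase $\rho_-$ or in the pure phase $\rho_+$. The two probabilities are those given by conservation of mass.

\begin{rem}
We do not estimate the size of the domains, and we do not decide whether $f$ has gaps other than the plateau. The theorems hold in either case.
\end{rem}

\section{the basic coupling}\label{sec:coupling}

A ring at bond $x$ puts $(\eta(x),\eta(x+1))$ in increasing order. On heights it acts by
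\begin{equation}\label{rule}
h(x)\longmapsto\min\{h(x)+1,\ h(x-1),\ h(x+1)+1\}.
\end{equation}
So the evolution of heights is monotone, and commutes with minima and with adding constants.

Stationary distributions have a stationary coupling, by time averaging. If they are extremal, the ergodic components of the coupling have the same marginals. Ergodicity of a coupling always refers to time.

We will often \emph{sort} an interval $I$. This means that during one unit of time the two bonds at its ends do not ring, while the bonds inside ring in a fixed sequence which makes every configuration increasing on $I$. The probability of this is bounded below in terms of $r$ and $|I|$. It stays positive if finitely many other bonds are required not to ring.

For two copies $\eta,\zeta$, we put a $+$ at $x$ if $\eta(x)>\zeta(x)$ and a $-$ if $\eta(x)<\zeta(x)$. These discrepancies keep their order and are never created. Two opposite ones annihilate when they are adjacent and the bond between them rings. After $I$ is sorted, it contains discrepancies of at most one sign. A \emph{block} is a maximal run of equal signs in the sequence of all discrepancies.

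\begin{lem}\label{lem:blocks}
Under a stationary coupling, a.s.\ there is at most one block, or there are exactly two blocks and both are infinite.
\end{lem}

\begin{proof}
Let $a(x)$ be the mean rate of annihilation at bond $x$. Discrepancies enter an interval at rate at most $2$, so $\sum_x a(x)\le1$.

Let $q(x)$ be the probability that $x$ carries a discrepancy and the next one to its right has the opposite sign. Fix $\ell$. By sorting, the case in which the next one is within distance $\ell$ contributes at most $C_\ell\sum_{y=x}^{x+\ell}a(y)$, which tends to zero as $|x|\to\infty$. The other case occurs at no more than $1+n/\ell$ of any $n$ consecutive sites. Hence $q$ has Ces\`aro mean zero on each half-line. The same holds for $q'$, defined with the next discrepancy to the left.

Consider the number of sign changes in $[m,n]$. Deleting a discrepancy cannot increase it. It increases only when a discrepancy enters next to one of opposite sign, so its mean rate of increase is at most $q(m-1)+q'(n+1)$. It decreases at every annihilation inside $[m,n]$ which removes a whole block. By stationarity the two mean rates agree. Letting $m\to-\infty$ and $n\to\infty$ along suitable sequences, we see that a.s.\ no block is ever removed.

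Suppose that with positive probability a finite block $B$ has a neighbouring block $B'$. Sort an interval containing just $B$ and the nearest $\min(|B|,|B'|)$ elements of $B'$. This removes a block with positive probability, a contradiction.
\end{proof}

For a function $F$ of the initial state and the clocks, let $D_{y,u}F$ be the change in $F$ caused by an extra ring at bond $y$ at time $u$. Let $P_t$ be the semigroup. The Markov property and the identity $LP_{T-u}=P_{T-u}L$ give, for local $g$ and $0<u<T$,
\begin{equation}\label{russo}
\sum_y\alpha_y\E\big[D_{y,u}\,g(\eta_T)\big]=\E\big[Lg(\eta_T)\big],\qquad
\sum_y\alpha_y\E\big[D_{y,u}\,h(x,T)\big]=\E\big[j_x(\eta_T)\big].
\end{equation}
The sums converge by finite speed of propagation. The first identity also holds for several coupled copies.

\begin{lem}\label{lem:cov}
For bounded $F$ and bounded deterministic $\varphi$ with compact support,
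\[
\Big|\sum_y\int\varphi(y,u)\,\alpha_y\,\E[D_{y,u}F]\,du\Big|\le\|F\|_\infty\Big(\sum_y\int\varphi(y,u)^2\,du\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
By the Mecke formula the sum on the left is $\E[FW]$, where $W$ is the integral of $\varphi$ against the compensated clocks. We have $\E W^2=\sum_y\alpha_y\int\varphi(y,u)^2du$ and $\alpha_y\le 1$.
\end{proof}

\section{absence of stationary shocks}\label{sec:shock}

In this section $\alpha$ is arbitrary. The next proposition excludes a stationary interface between a thinner phase on the left and a denser phase on the right, unless nothing moves.

\begin{prop}\label{prop:shock}
Let $(\eta,\zeta,\zeta')$ be an ergodic stationary coupling with the following properties a.s.
\begin{itemize}
\item[(L)] The set $\{\eta<\zeta\}$ is infinite and bounded above, and lies to the left of $\{\eta>\zeta\}$.
\item[(R)] The set $\{\eta>\zeta'\}$ is infinite and bounded below, and lies to the right of $\{\eta<\zeta'\}$.
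\end{itemize}
The sets $\{\eta>\zeta\}$ and $\{\eta<\zeta'\}$ may be empty. Then the current $J$ of $\eta$ is zero.
\end{prop}

\begin{proof}
\textbf{Step 1: backward paths.} Define a path of bonds $\Gamma=\Gamma_{x,\tau}$, run backwards in time from $\Gamma(\tau)=x$. It moves only when its current bond $y$ rings. According to the state of $\eta$ just before the ring, it goes to $y-1$ if $\eta(y)=0$, goes to $y+1$ if $\eta(y)=\eta(y+1)=1$, and stays at $y$ otherwise.

Each choice selects a term that attains the minimum in \eqref{rule}. Hence, for any other height function $\tilde h$ driven by the same clocks,
\begin{equation}\label{path}
\tilde h(\Gamma(t),t)-h(\Gamma(t),t)\quad\text{is non-increasing in }t.
\end{equation}
Also $\Gamma$ stays to the right of the path that steps left at every ring it meets. So $x-\Gamma(0)$ is stochastically dominated by a Poisson variable of mean $\tau$.

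\textbf{Step 2: the paths separate.} We claim that
\begin{equation}\label{separate}
\lim_{M\to\infty}\limsup_{\tau\to\infty}\big[\PP(\Gamma_{-M,\tau}(0)\ge0)+\PP(\Gamma_{M,\tau}(0)<0)\big]=0.
\end{equation}
Let $\delta(y,t)$ be the number of sites $z>y$ with $\eta_t(z)<\zeta_t(z)$; we call these minus sites. This number is finite by (L).

The quantity $\delta(\Gamma(t),t)$ is non-increasing in $t$. Indeed, rings at other bonds can only annihilate. Consider a ring at the bond $y$ of the path. If the path came from $y-1$, the count before the ring included both $y$ and $y+1$. In the other two cases $\eta(y+1)=1$ after the ring, so the new count involves only sites $z\ge y+2$, and these were counted before.

Call a ring a \emph{$k$-ring} if the $k$th and $(k+1)$th minus sites from the right are adjacent and the ring is at the bond $y$ between them. Such rings have positive rate. To see this, note that by (L) there is no discrepancy between these two sites, so sorting the interval that they span makes them adjacent. During the sorting we forbid rings at the further bonds up to and including the one just after the last minus site. By ergodicity, $k$-rings occur infinitely often.

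If $\delta=k$ along the path just after a $k$-ring, then the path is at $y$. Since $\eta(y)=0$, it came from $y-1$, where $\delta=k+1$. For fixed $K$, with probability tending to one, $[0,\tau]$ contains a $K$-ring, later a $(K-1)$-ring, and so on down to a $1$-ring. On this event $\delta(-M,\tau)\ge1$ implies $\delta(\Gamma_{-M,\tau}(0),0)>K$. Since $\delta$ is non-increasing in its first argument, stationarity gives
\[
\limsup_{\tau\to\infty}\PP(\Gamma_{-M,\tau}(0)\ge0)\le\PP(\delta(-M,0)=0)+\PP(\delta(0,0)>K).
\]
Let $K\to\infty$ and then $M\to\infty$.

For the second term of \eqref{separate}, count instead the sites $z\le y$ with $\eta_t(z)>\zeta'_t(z)$. This count is also non-increasing along the path. If the path came from $y+1$, the earlier count included both $y$ and $y+1$, and otherwise $\eta(y)=0$ after the ring. A ring between two adjacent such sites sends the backward path to the right. The same argument therefore applies, using (R).

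\textbf{Step 3: an extra ring.} Put $p_\tau(x,y)=\alpha_y\E[D_{y,T-\tau}h(x,T)]$. By stationarity this does not depend on $T>\tau$. An extra ring raises one height by at most one. By monotonicity and \eqref{path}, $D_{y,u}h(x,T)\in\{0,1\}$, and it is zero unless $\Gamma_{x,T}(u)=y$. Together with \eqref{russo} this gives
\[
\sum_y p_\tau(x,y)=J,\qquad 0\le p_\tau(x,y)\le\PP(\Gamma_{x,\tau}(0)=y).
\]
Suppose that $J>0$. By \eqref{separate} and the Poisson bound of Step 1, there are $M$ and $\tau_0$ such that
\[
\sum_{-3\tau\le y<0}\big(p_\tau(-M,y)-p_\tau(M,y)\big)\ge J/2\qquad\text{for all }\tau\ge\tau_0 .
\]
Apply Lemma \ref{lem:cov} to $F=h(-M,T)-h(M,T)\in[0,2M]$, with
\[
\varphi(y,T-\tau)=\tau^{-1}\mathbf 1_{\{-3\tau\le y<0\}}\mathbf 1_{\{\tau_0\le\tau\le T\}}.
\]
We obtain $\tfrac J2\log(T/\tau_0)\le2M\sqrt{3\log(T/\tau_0)}$, which is false for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}(1)]
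The empty and full configurations are comparable with everything, so take an ergodic stationary coupling of two elements with positive current. Having two infinite blocks in a given order is a time-invariant event. If it had probability one, the copy that is smaller on the left would satisfy (L) and (R), with $\zeta=\zeta'$ the other copy. This contradicts Proposition \ref{prop:shock}. By Lemma \ref{lem:blocks} and ergodicity, one copy therefore lies below the other a.s.

In particular, two stationarily coupled copies of the same element coincide. Given two stationary couplings of $\pi_1,\dots,\pi_m$, couple them stationarily with each other. The two copies of each $\pi_i$ then coincide, so the couplings are equal.
\end{proof}

The coupling $\eta^0\le\dots\le\eta^m$ of $\pi^0<\dots<\pi^m$ is a multi-type process. For $1\le i\le m$, a site with $\eta^{i-1}=0$ and $\eta^i=1$ holds a \emph{marked particle of class $i$}. Smaller classes are stronger. Two marked particles change order only when a stronger one at $x$ \emph{overtakes} a weaker one at $x+1$.

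\begin{lem}\label{lem:three}
Let $\pi^0<\pi^1<\pi^2$ be in $\cC(\alpha)$. If $J(\pi^0)=J(\pi^1)$, then $J(\pi^2)\le J(\pi^1)$. If $J(\pi^1)=J(\pi^2)$, then $J(\pi^0)\le J(\pi^1)$.
\end{lem}

\begin{proof}
Assume $J(\pi^0)=J(\pi^1)$. For some $x$, with positive probability, there is a particle of class $1$ at $x$ at time zero. Tag it.

The net flux of class $1$ across bond $x$ is integer valued and has stationary ergodic increments of mean zero. By recurrence \cite{A}, it vanishes at arbitrarily large times. At those times the tagged particle is at or to the left of $x$. No particle of class $2$ can pass it from left to right. So at those times the net flux of class $2$ across bond $x$ is at most zero. This flux grows at rate $J(\pi^2)-J(\pi^1)$, which proves the first claim. The second follows by exchanging particles with holes and reflecting space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}(2)]
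We may assume $J\ge0$. By compactness some $\pi^*\in\cC(\alpha)$ has current $J^*$. Among three elements with current $J<J^*$, two lie on the same side of $\pi^*$. This contradicts Lemma \ref{lem:three}.
\end{proof}

\section{equilibria in a random environment}\label{sec:eq}

An \emph{equilibrium} is a translation-invariant law $\mu$ of $(\alpha,\eta)$ such that $\alpha\sim Q$ and the conditional law of $\eta$ is a.s.\ stationary in the environment $\alpha$. Under $\mu$ the density $d$ of $\eta$ exists, by the ergodic theorem.

The dynamics conserves $d$. So almost every extremal component $\pi$ of the conditional law has a constant density $d$, and belongs to $\cC(\alpha)$. By \eqref{hydro}, $J(\pi)=f(d)$. Hence
\begin{equation}\label{bary}
\mu(\eta(0))=\E\, d,\qquad \mu(j_0)=\E f(d).
\end{equation}

\begin{prop}\label{prop:exist}
For each $\rho\in\cE$ there is an equilibrium $Q(d\alpha)\nu_\rho^\alpha(d\eta)$ such that, for a.e.\ $\alpha$, $\nu^\alpha_\rho$ belongs to $\cC(\alpha)$ and has density $\rho$.
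\end{prop}

\begin{proof}
Start from the Bernoulli measure of density $\rho$. Let $\mu$ be a limit point of the time averages of the law of $(\alpha,\eta_t)$. It is an equilibrium with $\mu(\eta(0))=\rho$. By \eqref{hydro} and uniform integrability, $\mu(j_0)=\lim\E h(0,t)/t=f(\rho)$. The point $(\rho,f(\rho))$ is an extreme point of the region under the graph of $f$, so \eqref{bary} forces $d=\rho$ a.s.

Given $\alpha$, sample two extremal components $\pi,\pi'$ independently. The law of $(\alpha,\pi,\pi')$ is translation invariant, since the extremal decomposition is unique. The two components are ordered, by Theorem \ref{thm:order}. Thus
\[
\E\big|\pi(\eta(0))-\pi'(\eta(0))\big|=\frac1n\,\E\Big|\sum_{x=1}^n\big(\pi(\eta(x))-\pi'(\eta(x))\big)\Big|\longrightarrow0 .
\]
Ordered measures with the same one-site marginals are equal. So $\pi=\pi'$, and the conditional law of $\eta$ is itself extremal.
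\end{proof}

\section{overtaking}\label{sec:over}

The following is the main step. Its proof uses many classes at once, because a distribution that produces overtakings at one bond need not produce them at a comparable rate elsewhere.

\begin{prop}\label{prop:gap}
Let $(\rho_1,\rho_2)$ be a gap. For a.e.\ $\alpha$ there is no $\pi\in\cC(\alpha)$ with $\nu^\alpha_{\rho_1}<\pi<\nu^\alpha_{\rho_2}$.
\end{prop}

\begin{proof}
For $\nu^\alpha_{\rho_1}\le\pi\le\nu^\alpha_{\rho_2}$ in $\cC(\alpha)$, let $s_x(\pi)$ be the mean rate of overtakings at bond $x$ in the coupling of these three measures. Put $s(\alpha)=\sup_\pi s_0(\pi)$, so that $\sup_\pi s_x(\pi)=s(\theta_x\alpha)$.

The function $s$ is measurable. Indeed, it is the maximum of a continuous linear functional over the compact set of ordered stationary triples with the given outer marginals, and this set depends measurably on $\alpha$. We first show that $s=0$ a.s.

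\textbf{Step 1: one multi-type system.} Let $v$ be the slope of $f$ on the gap. Fix $K$ and put $T=Kn$. Let $W_t$ be the window of $n$ sites between the bonds
\[
b_0(t)=\lfloor vt\rfloor\quad\text{and}\quad b_1(t)=\lfloor vt\rfloor+n .
\]
Fix $\alpha$. For each bond $x$ that lies inside some $W_t$ with $t\le T$, choose $\pi_x$ with $s_x(\pi_x)\ge s(\theta_x\alpha)/2$. List these measures together with the two endpoints as
\[
\nu^\alpha_{\rho_1}=\pi^0<\pi^1<\dots<\pi^m=\nu^\alpha_{\rho_2},
\]
and run their stationary coupling, with heights $h^0,\dots,h^m$.

Let $O$ be the number of overtakings between marked particles inside the window during $[0,T]$. By uniqueness of couplings, the triple $(\pi^0,\pi_x,\pi^m)$ overtakes at bond $x$ at rate $s_x(\pi_x)$. Each such event is an overtaking in the full system. Writing $\E^\alpha$ for expectation in the fixed environment,
\begin{equation}\label{lower}
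\E^\alpha O\ge\frac12\int_0^T\sum_{b_0(t)<x<b_1(t)}s(\theta_x\alpha)\,dt .
\end{equation}

\textbf{Step 2: all boundary fluxes are small.} For $a\in\{0,1\}$ let
\[
\Delta^i_a(t)=h^i(b_a(t),t)-h^i(b_a(0),0),\qquad \Phi_a^i=\Delta_a^i-\Delta_a^0 .
\]
Then $\Phi^i_a$ is the net number of marked particles of class at most $i$ that have crossed $b_a$ from left to right. Let $S_a$ be the analogue of $\Delta_a^i$ for the initial configuration $\mathbf 1_{\{x\le b_a(0)\}}$.

Normalize all initial heights to vanish at $b_a(0)$. Then $h^i$ starts above $\min(h^0,h^m)$ and below the height function of $\mathbf 1_{\{x\le b_a(0)\}}$. By \eqref{rule} these inequalities persist, so $\min(\Delta^0_a,\Delta^m_a)\le\Delta_a^i\le S_a$. Hence, for all $i$, $a$ and $t\le T$,
\[
|\Phi^i_a(t)|\le R:=\max_{a}\,\sup_{t\le T}\big(S_a(t)-\min(\Delta^0_a(t),\Delta^m_a(t))\big).
\]
The law of $R$ does not depend on the choice of the $\pi_x$. By concavity,
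\[
f(\rho_1)-v\rho_1=f(\rho_2)-v\rho_2=\max_\sigma(f(\sigma)-v\sigma).
\]
So \eqref{hydro} and translation invariance give $R/n\to0$ in probability, after averaging over $\alpha$.

Let $B$ be the number of rings at the bonds $b_0(t),b_1(t)$, plus the number of moves of these two bonds, during $[0,T]$. Then $R\le2B$, and all moments of $B/n$ are bounded. Therefore
\begin{equation}\label{small}
\E R=o(n),\qquad \E[B(R+1)]=o(n^2).
\end{equation}

\textbf{Step 3: counting inversions.} Let $I(t)$ be the number of pairs of marked particles in $W_t$ in which the left one is strictly stronger. An overtaking inside the window lowers $I$ by one. Other rings inside the window leave it unchanged.

Let $N_i(t)$ be the number of marked particles in $W_t$ of class at most $i$. Step 2 gives $|N_i(t)-N_i(0)|\le2R$. A particle of class $i$ that enters on the left adds $N_m-N_i$ to $I$, and one that enters on the right adds $N_{i-1}$. Leaving subtracts the same amounts. We treat an exchange at the boundary as an exit followed by an entry. There are at most $2B$ entries and exits.

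Replace every $N_i$ by its initial value. This makes a total error of at most $CB(R+1)$, for an absolute constant $C$. The boundary contribution to $I(T)-I(0)$ then becomes
\[
\sum_{i=1}^m\big(\Phi_0^i(T)-\Phi_0^{i-1}(T)\big)\big(N_m(0)-N_i(0)\big)-\sum_{i=1}^m\big(\Phi_1^i(T)-\Phi_1^{i-1}(T)\big)N_{i-1}(0).
\]
We have $\Phi^0_a=0$, and $N_i(0)$ increases in $i$ from $0$ to at most $n$. Summation by parts therefore bounds the absolute value of this expression by $3nR$. Since $I(0)\le n^2$ and $I(T)\ge0$,
\[
O\le n^2+3nR+CB(R+1).
\]
Combine this with \eqref{lower}, average over $\alpha$, and use \eqref{small}:
\[
\tfrac12(n-1)Kn\,\E s\le n^2+o(n^2).
\]
Thus $\E s\le2/K$ for every $K$. So a.s.\ $s(\theta_x\alpha)=0$ for all $x$.

\textbf{Step 4: no overtaking means a shock.} Suppose that $\pi$ lies strictly between the two endpoints, and let $\eta^0\le\eta^1\le\eta^2$ be the coupling of the three measures. By ergodicity both classes are present a.s.

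If a particle of class $1$ lay to the left of a particle of class $2$, sorting the interval that they span would cause an overtaking. By Step 3 this has probability zero. So class $2$ lies entirely to the left of class $1$. Marked particles have density $\rho_2-\rho_1>0$ on both half-lines, so both classes are infinite.

Now Proposition \ref{prop:shock} applies with $\eta=\eta^1$, $\zeta=\eta^2$ and $\zeta'=\eta^0$. It gives $J(\pi)=0$. But $\pi\in\cC(\alpha)$ is neither empty nor full, so this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Let $\mathcal D$ be a countable dense subset of $\cE$ containing $0$, $1$, $\rho_\pm$ and the endpoints of all gaps. Take $\alpha$ for which \eqref{hydro} holds, Proposition \ref{prop:exist} holds for all $\rho\in\mathcal D$, and Proposition \ref{prop:gap} holds for all gaps. We drop the superscript $\alpha$. By Theorem \ref{thm:order}, $\nu_\rho$ increases with $\rho\in\mathcal D$.

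The average of $\nu_\rho(\eta(x))$ over $\alpha$ is $\rho$. By monotone convergence we may therefore also assume that $\rho\mapsto\nu_\rho(\eta(x))$ is continuous on $\mathcal D$, for every $x$.

\emph{Every $\pi\in\cC(\alpha)$ has a density in $\cE$.} Put
\[
a=\sup\{\rho\in\mathcal D:\nu_\rho\le\pi\},\qquad b=\inf\{\rho\in\mathcal D:\pi\le\nu_\rho\}.
\]
By the total order, $a\le b$ and $(a,b)$ contains no point of $\mathcal D$. If $a<b$, then $(a,b)$ is a gap and $\nu_a<\pi<\nu_b$, contrary to Proposition \ref{prop:gap}. So $a=b\in\cE$, and by comparison $\pi$ has density $a$. Its current is $f(a)$, by \eqref{hydro}.

\emph{Each density occurs at most once.} Let $\rho\in\mathcal D$, and suppose that $\pi>\nu_\rho$ has density $\rho$. If $\rho$ is the left endpoint of a gap, this contradicts Proposition \ref{prop:gap}. Otherwise there are $\rho_k\downarrow\rho$ in $\mathcal D$ with $\rho_k>\rho$. Then $\pi\le\nu_{\rho_k}$, and continuity gives $\pi=\nu_\rho$, again a contradiction. The case $\pi<\nu_\rho$ is symmetric.

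If $\rho\in\cE\setminus\mathcal D$, then $\rho<\rho_-$ or $\rho>\rho_+$. Two distinct elements with density $\rho$ would have the same current $f(\rho)<f(\rho_-)$, and would lie on the same side of $\nu_{\rho_-}$. This contradicts Lemma \ref{lem:three}.

\emph{Each $\rho\in\cE$ occurs.} A point $\rho\in\cE\setminus\mathcal D$ is approached by $\mathcal D$ from both sides. The limit of $\nu_{\rho'}$ as $\rho'\uparrow\rho$ in $\mathcal D$ is stationary, and by comparison it has density $\rho$. Any of its extremal components which has density $\rho$ is the required element.
\end{proof}

\section{phase separation}\label{sec:sep}

Let $\mu$ be an equilibrium. By Theorem \ref{thm:class}, $d\in\cE$ a.s., and given $(\alpha,d)$ the configuration has law $\nu_d^\alpha$. The conditional law of $d$ given $\alpha$ is a shift-invariant function of $\alpha$, so $d$ is independent of $\alpha$.

Fix $\rho$. Let $\rho_1,\rho_2$ be the endpoints of the gap containing $\rho$, or put $\rho_1=\rho_2=\rho$ if $\rho\in\cE$. If $\E d=\rho$ and $d\in[\rho_1,\rho_2]$ a.s., then $\mu=\mu_\rho$. By \eqref{bary} and the case of equality in Jensen's inequality, it follows that
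\begin{equation}\label{identify}
\mu(\eta(0))=\rho\ \text{ and }\ \mu(j_0)\ge f(\rho)\quad\Longrightarrow\quad\mu=\mu_\rho .
\end{equation}

\begin{lem}\label{lem:limit}
For any $\alpha$, any finitely many coupled copies $\eta_t$ and any local function $g$, we have $\E[Lg(\eta_t)]\to0$ as $t\to\infty$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:cov} to $F=g(\eta_t)$, with $\varphi(y,t-\tau)=\tau^{-1}\mathbf 1_{\{|y|\le3\tau\}}$ for $1\le\tau\le t$. By finite speed of propagation, the terms with $|y|>3\tau$ contribute at most $Ce^{-c\tau}$ to the first sum in \eqref{russo}. Hence
\[
|\E[Lg(\eta_t)]|\log t\le\|g\|_\infty\sqrt{7\log t}+C',
\]
where the constants depend only on $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}(1)]
As in Proposition \ref{prop:exist}, each limit point of the time averages of the law of $(\alpha,\eta_t)$ is an equilibrium with mean density $\rho$ and mean current $f(\rho)$. By \eqref{identify} it equals $\mu_\rho$.

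To remove the time average, run also $\zeta^1$ and $\zeta^2$. Start them from $\nu^\alpha_{\rho_1}$ and $\nu^\alpha_{\rho_2}$, independently of each other and of $\eta_0$ given $\alpha$. Put
\[
\beta(t)=\PP(\eta_t(0)<\zeta^1_t(0))+\PP(\eta_t(0)>\zeta^2_t(0)).
\]
The joint law is translation invariant and discrepancies are never created, so $\beta$ is non-increasing.

Take any limit point of the joint law, with or without time averaging. Given $\alpha$ it is a stationary coupling; without time averaging this follows from Lemma \ref{lem:limit}. By Theorem \ref{thm:order}, $\eta$ is a.s.\ comparable with each $\zeta^i$. The ergodic theorem then gives
\[
\beta(\infty)=\E(\rho_1-d)^++\E(d-\rho_2)^+,
\]
where $d$ is the density of $\eta$ under the limit point.

For a time-averaged limit the right side is zero. Hence it is zero for every limit point. So every limit point has $d\in[\rho_1,\rho_2]$ and $\E d=\rho$, and its $(\alpha,\eta)$ marginal is $\mu_\rho$.
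\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}(2)]
Extend $(\alpha,\eta)$ periodically to $\Z$. By rotation invariance, every limit point is an equilibrium with mean density $\rho$. Let $J_N$ be the stationary current on the ring, averaged over $\alpha$. By \eqref{identify} it suffices to show that $\liminf J_N\ge f(\rho)$.

Put $\rho_N=\lfloor\rho N\rfloor/N$ and
\[
m(t)=\min_x\big(h(x,t)+\rho_Nx\big).
\]
The function being minimized is $N$-periodic and $1$-Lipschitz, and $m$ is non-decreasing in $t$. Since $m(t)-h(0,t)$ is a function of $\eta_t$, stationarity gives $\E[m(t)-m(0)]=J_Nt$.

Take $t=N/10$. For $|y|\le N$ we have $h(y,0)\ge m(0)-1+\lfloor-\rho y\rfloor$. With probability tending to one, $h(0,t)$ depends only on the data within distance $N/3$ of the origin. There the rates and clocks are distributed as on $\Z$. Monotonicity and \eqref{hydro} give, in probability,
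\[
h(0,t)\ge m(0)+f(\rho)t-o(N).
\]
By rotation invariance the same bound holds for $h(x,t)+\rho_Nx$ at each point $x$ of a grid with spacing $\varepsilon N$. The Lipschitz property then gives $m(t)-m(0)\ge f(\rho)t-\varepsilon N-o(N)$ in probability. As $m(t)-m(0)\ge0$, taking expectations and letting $\varepsilon\to0$ completes the proof.
\end{proof}

\end{document}
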